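\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\DN}{DN}
\newcommand{\R}{\mathbb R}
\newcommand{\cO}{\mathcal O}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\ve}{\varepsilon}
\newcommand{\gE}{g_{\rm e}}

\begin{document}

\title[Inhomogeneous Fillings of Flat Tori]{Inhomogeneous Poincar\'e--Einstein Fillings of Flat Tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every dimension $d\geq4$ we construct Poincar\'e--Einstein manifolds whose conformal infinity is a flat torus and whose Dirichlet-to-Neumann tensor is not translation invariant. It follows that the isometry extension property fails in all of these dimensions; a counterexample was previously known in dimension nine. The fillings are obtained by gluing, and their Dirichlet-to-Neumann tensors are computed by treating them as boundary values of conformal curvature. They yield static vacuum black holes with negative cosmological constant, any prescribed flat torus at infinity, and any number of spherical horizons. For $d\geq 5$ they also yield complete, horizon-free, static solutions of negative mass with flat toroidal infinity that are not Horowitz--Myers solitons.
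\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a compact manifold of dimension $d=n+1\geq4$, with boundary $\Sigma$ and interior $M_+$. A metric $g^o$ on $M_+$ is {\it Poincar\'e--Einstein} if
$$
\Ric(g^o)=-n\,g^o
$$
and if $z^2g^o$ extends to a metric on $M$, where $z$ is a defining function for $\Sigma$. The conformal class so induced on $\Sigma$ is the {\it conformal infinity}, and $(M_+,g^o)$ is called a {\it filling} of it. The standard fillings of a flat torus are the {\it toral metrics}
\begin{equation}\label{toral}
g_0=\frac{dr^2}{r^2(1-r^{-n})}+r^2(1-r^{-n})\,d\theta^2+r^2g_{\R^{n-1}}\,,\qquad r\geq1\,.
\end{equation}
Here $\theta$ is arclength along a simple closed geodesic of the torus, scaled to have length $4\pi/n$; see~\cite[Examples 2.2]{An1}. Taking $\theta$ as imaginary time gives the toroidal Kottler black hole. Taking one of the other directions gives the Horowitz--Myers soliton~\cite{HM}.

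Every translation of the torus extends to an isometry of $g_0$. The {\it isometry extension problem} asks if this is a general phenomenon: when $\pi_1(M,\Sigma)=0$, is each Killing field of a boundary metric the boundary value of a Killing field of $g^o$? An affirmative answer was stated by Anderson and Herzlich~\cite{AH}. It would reduce the classification of fillings of homogeneous boundaries to ordinary differential equations. Recently, however, Delay~\cite{De} found a counterexample on the nine-manifold $\R^2\times S^3\times S^2\times S^2$. His construction relies on the instability of B\"ohm's Einstein metrics on $S^3\times S^2$, and his conformal infinity is neither homogeneous nor conformally flat. To our knowledge the problem has remained open in dimension four, and for flat boundaries in every dimension $d\geq4$.

\smallskip

The obstruction to extending a symmetry lives on the boundary. A metric $\bar g$ in the conformal infinity determines a collar in which $g^o=z^{-2}(dz^2+\bar g_z)$ and $\bar g_0=\bar g$~\cite{GL}. When $\bar g$ is flat, the first Taylor coefficient not fixed by $\bar g$ is the {\it Dirichlet-to-Neumann tensor}
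$$
\DN^{(d)}:=\partial_z^{\,n}\,\bar g_z\big|_{z=0}\,.
$$
A boundary isometry that extends to the interior must preserve $\DN^{(d)}$. The difficulty is that Einstein metrics produced by elliptic methods do not come in this normal form. The regularity theorem that supplies the normal form~\cite{CDLS} does so by a diffeomorphism with fewer than two derivatives at $\Sigma$.

Here we use the main idea of Blitz, Gover, Kopi\'nski and Waldron~\cite{BGKW}, namely that $\DN^{(d)}$ is a conformally invariant boundary value of curvature. For even $d$ they express it through the Cotton and Bach tensors. For odd $d$ and conformally flat boundary they identify it with the leading boundary jet of the tractor curvature. Such an expression can be evaluated in any gauge. We need only the case of a flat boundary, where it reduces to the electric part of the Weyl tensor (compare~\cite{AD}). This lets us compute the Dirichlet-to-Neumann tensors of metrics built by gluing. Our first result settles the four-dimensional problem.

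\begin{theorem}\label{four}
Let $T^2$ be any flat two-torus and let $N\geq1$. If the length $\beta$ of the circle $S^1_\beta$ is small enough, then the flat torus $\Sigma=T^2\times S^1_\beta$ has a filling $(M^4_+,g^o)$ with
$$
\pi_1(M,\Sigma)=0\,,\qquad \chi(M)=2N\,,\qquad \bar\nabla\DN^{(4)}\not\equiv0\,.
$$
Of the three-dimensional space of Killing fields of $\Sigma$, exactly a two-dimensional subspace extends to Killing fields of $g^o$.
\end{theorem}

\noindent
This is a special case of our main theorem.

\begin{theorem}\label{main}
Let $3\leq m\leq n=d-1$ and $N\geq1$, and let $T^{m-1}$ and $T^{n-m}$ be any flat tori. For all sufficiently small $\beta$, the flat torus
$$
\Sigma=T^{m-1}\times S^1_\beta\times T^{n-m}
$$
has a filling $(M_+^d,g^o)$ with $\pi_1(M,\Sigma)=0$ and the following properties.
\begin{enumerate}
\item[(i)] The action of $O(2)$ on $S^1_\beta$ extends isometrically. Its fixed point set consists of $N$ copies of $S^{m-1}\times T^{n-m}$.
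\item[(ii)] The translations of $\Sigma$ that preserve $\DN^{(d)}$ form a subgroup of codimension $m-2$ with $N$ components. These are exactly the translations that extend to isometries of $g^o$.
\end{enumerate}
\end{theorem}

\noindent
When $m=n$ the last factor of $\Sigma$ is a point, and only two of the $n$ independent Killing fields extend. Translating the boundary gives an $(m-2)$-torus of fillings with the same Dirichlet data and pairwise distinct Neumann data. Proposition~\ref{expansion} gives the leading term, as $\beta\to0$, of every Fourier coefficient of $\DN^{(d)}$.

\smallskip

These fillings also bear on the uniqueness problem for static vacuum spacetimes with negative cosmological constant and toroidal infinity. Harvie and Wang~\cite[Theorem 1.8]{HW} characterize the four-dimensional Kottler black hole under a hypothesis on the horizon topology. Galloway, Surya and Woolgar~\cite{GSW} characterize the Horowitz--Myers soliton among solutions of negative mass, under a convexity condition at infinity and a condition on the fundamental group. Without hypotheses of this kind, uniqueness fails.

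\begin{theorem}\label{static}
There are static solutions of $\Ric=-(d-1)g$ in spacetime dimension $d$ of the following two types.
\begin{enumerate}
\item[(a)] For $d\geq4$, any flat torus $T^{d-2}$ and any $N\geq1$: black holes of negative mass with conformal infinity $\R\times T^{d-2}$, whose horizon consists of $N$ spheres. The spheres have a common surface gravity, which can be any sufficiently large number.
\item[(b)] For $d\geq5$, any flat torus $T^{d-3}$ and all small $\beta$: solutions of negative mass with conformal infinity $\R\times T^{d-3}\times S^1_\beta$, complete time slices and no horizon, that are not locally isometric to a Horowitz--Myers soliton.
\end{enumerate}
\end{theorem}

Black holes localized at the bottom of the soliton were predicted, for non-compact boundary, by Aharony, Minwalla and Wiseman~\cite{AMW}. They were found numerically by Figueras and Tunyasuvunakool~\cite{FT}. We follow their physical picture, and insert small Schwarzschild metrics along the core $r=1$ of~\eqref{toral}. The analytic scheme is the usual one for gluing Einstein metrics~\cite{An2,MP,Bi}. For positive cosmological constant, static solutions have recently been constructed by gluing in small black holes, by LeFloch and Rozoy~\cite{LR} and by McCormick~\cite{Mc}.

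Section~\ref{flat} collects what we need about flat conformal infinities and toral metrics. Section~\ref{fillings} constructs the fillings and proves the theorems above. A rigidity lemma for the Schwarzschild metric is proved in Appendix~\ref{app}.

\subsection{Conventions}
Bars denote boundary quantities. In an orthonormal frame $R_{abab}$ is a sectional curvature, $W$ is the Weyl tensor, and $(\mathring Rh)_{ab}:=R_{acbd}h^{cd}$. We write $\Delta=-\nabla^*\nabla$, and $\Delta_L$ is the Lichnerowicz Laplacian with leading term $\nabla^*\nabla$. Set
\begin{gather*}
E(g):=\Ric(g)+ng\,,\qquad L_g:=\Delta_L+2n\,,\\
(\cB_gh)_b:=-\nabla^ah_{ab}+\tfrac12\nabla_b\tr h\,,\qquad(\delta^*_g\omega)_{ab}:=\nabla_{(a}\omega_{b)}\,.
\end{gather*}
Denoting linearizations by a prime, we have the standard identities
\begin{equation}\label{ids}
E'_g=\tfrac12L_g-\delta_g^*\cB_g\,,\qquad \cB_gE(g)=0\,,\qquad 2\cB_g\delta^*_g=\nabla^*\nabla-\Ric\,.
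\end{equation}
For Einstein metrics $\cB\Delta_L=(\nabla^*\nabla+\Ric)\cB$, and if $E(g)=0$ then $L_g=\nabla^*\nabla-2\mathring R$.

We fix $\alpha\in(0,1)$ and
$$
\mu:=n-\tfrac12\,.
$$
Note that $\mu>2$ and $\mu>n/2$. On a conformally compact manifold, $C^{j,\alpha}_\mu:=z^\mu C^{j,\alpha}$, where H\"older norms are those of the complete metric. The symbol $\cO(\cdot)$ denotes a pointwise bound. We write $\cO_j(\cdot)$ if the bound persists under $j$ derivatives, of the form $z\partial$ near $\Sigma$, or $|y|\partial_y$ near the origin of a coordinate $y$. Extensions of boundary isometries are understood to be $C^1$ diffeomorphisms of $M$.

\section{Flat Conformal Infinities}\label{flat}

Let $(\Sigma^n,\bar g)$ be a flat torus with Euclidean coordinate fields $\partial_i$. On a collar $[0,z_0)\times\Sigma$ we take components of tensors in the frame
$$
e_0:=z\partial_z\,,\qquad e_i:=z\partial_i\,,
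$$
which is orthonormal for the hyperbolic metric $g_{\rm hyp}:=z^{-2}(dz^2+\bar g)$.

Suppose that $E(g)=0$ on the collar, that $z^2g$ is $C^2$ up to $\Sigma$, and that $z^2g=dz^2+\bar g$ along $\Sigma$. The obstruction tensor of a flat metric vanishes. So by~\cite[Theorem A]{CDLS} there is a collar diffeomorphism $\Phi$, of class $C^1$ up to $\Sigma$ and equal to the identity there, such that $z^2\Phi^*g=dz^2+\bar g_z$ is smooth up to $\Sigma$. Thus $g$ is smoothly conformally compact for the smooth structure defined by $\Phi$. The Fefferman--Graham expansion~\cite{FG} reads
\begin{equation}\label{FG}
\bar g_z=\bar g+z^nY+\cO_\infty(z^{n+1})\,,\qquad \tr_{\bar g}Y=0\,,\qquad \DN^{(d)}=n!\,Y\,.
\end{equation}
The curvature description of~\cite{BGKW} takes the following form, in which $\Phi$ does not appear.

\begin{lemma}\label{weyl}
For $g$ as above, uniformly on $\Sigma$,
\begin{equation}\label{DNW}
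\lim_{z\to0}z^{-n}\,W^g(e_0,e_i,e_0,e_j)=-\frac{n(n-2)}{2\,n!}\,\DN^{(d)}_{ij}\,.
\end{equation}
Any isometry of $\bar g$ that extends to an isometry of $g$ preserves $\DN^{(d)}$.
\end{lemma}

\begin{proof}
Suppose first that $\Phi$ is the identity. Modulo $\cO(z^{n-1})$, the curvature of $dz^2+\bar g_z$ is determined by
$$
R_{zizj}=-\tfrac12n(n-1)z^{n-2}Y_{ij}\,,
$$
and the components with fewer $z$ indices vanish. Because $Y$ is trace-free, to the same accuracy the Schouten tensor is tangential and equals $R_{zizj}/(n-1)$. Hence
\begin{equation}\label{Wlin}
W_{zizj}=-\tfrac12n(n-2)z^{n-2}Y_{ij}+\cO(z^{n-1})\,.
\end{equation}
By conformal invariance of the Weyl tensor, the covariant tensor $z^{4-n}W^g$ extends continuously to $\Sigma$ and~\eqref{DNW} holds.

In general, at a point of $\Sigma$ the differential $d\Phi$ is conformal for $dz^2+\bar g$, fixes $T\Sigma$, and preserves the inward side. So it is the identity, and $\Phi^*z/z\to1$. The boundary value of the continuous tensor $z^{4-n}W^g$ is therefore unchanged by $\Phi$. The same argument, applied to an isometry of $g$, proves the last statement.
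\end{proof}

We also need Lee's Fredholm theorem~\cite[Theorem C and Proposition D]{Lee}. If $g$ is smoothly conformally compact and its sectional curvatures tend to $-1$, then
$$
L_g:C^{j+2,\alpha}_\mu\longrightarrow C^{j,\alpha}_\mu
$$
is Fredholm of index zero for every $j\geq0$. (This holds for any weight in $(0,n)$.) Since $\mu>n/2$, the range is $L^2$-orthogonal to the kernel. By the index count it is the whole orthogonal complement. Averaging then gives the following form of the {\it Fredholm alternative}: if $L_g$ is injective on the tensors invariant under a compact group of isometries, then it is bijective on them.

\smallskip

From now on $\Sigma$ is as in Theorem~\ref{main}. Write $T^{m-1}=\R^{m-1}/\Lambda$, pick a primitive vector in $\Lambda$, and rescale $\bar g$ by a constant so that this vector has length $4\pi/n$. Choose coordinates with
$$
\bar g=d\theta^2+|dx|^2+d\tau^2+|dt|^2\,,\qquad x\in\R^{m-2}\,,\quad\tau\in S^1_\beta\,,\quad t\in T^{n-m}\,,
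$$
where $\theta$ runs along the chosen vector. Let $M_0$ be $[1,\infty)\times\Sigma$ with the $\theta$-circles collapsed at $r=1$. It carries the smooth metric $g_0$ of~\eqref{toral}, with $g_{\R^{n-1}}=|dx|^2+d\tau^2+|dt|^2$. Put $z:=1/r$ and $L_0:=L_{g_0}$, and let $s$ be the distance from the core $\{r=1\}$.

The curvature operator of $g_0$ is diagonal on coordinate planes. The sectional curvatures are
\begin{equation}\label{sec}
-1+\tfrac12(n-1)(n-2)z^n\,,\qquad -1-\tfrac12(n-2)z^n\,,\qquad -1+z^n\,,
\end{equation}
according as the plane contains two, one, or none of $\partial_r,\partial_\theta$. So by Lemma~\ref{weyl} the Dirichlet-to-Neumann tensor of $g_0$ is
\begin{equation}\label{DN0}
\DN_0=(n-1)!\,(\bar g-n\,d\theta^2)\,.
\end{equation}
Non-degeneracy of metrics of Kottler type was studied through master equations in~\cite{CDK}. The case we need has a short direct proof.

\begin{lemma}\label{nondeg}
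The operator $L_0:C^{j+2,\alpha}_\mu\to C^{j,\alpha}_\mu$ is an isomorphism.
\end{lemma}

\begin{proof}
It suffices to show that $L_0h=0$ forces $h=0$. The trace of $h$ solves $(\nabla^*\nabla+2n)\tr h=0$ and decays, so it vanishes.

Split each tangent space as $\R^2\oplus\R^{n-1}$, the first summand being the $(r,\theta)$-plane. By~\eqref{sec}, the operator $\mathring R-1$ has four eigenvalues on trace-free tensors:
$$
-\tfrac12(n-1)(n-2)z^n\,,\qquad -z^n\,,\qquad \tfrac12(n-2)z^n\,,\qquad\tfrac12(n-2)(n+1)z^n\,.
$$
They belong, in order, to the trace-free tensors on $\R^2$, those on $\R^{n-1}$, the mixed tensors, and $(n-1)g_0|_{\R^2}-2g_0|_{\R^{n-1}}$. Thus
$$
2\langle\mathring Rh,h\rangle\leq\big(2+(n-2)(n+1)z^n\big)|h|^2\,.
$$
The smooth positive function $v:=r^{1-n}$ obeys $-\Delta v/v=(n-1)+(n-1)^2z^n$. We may integrate by parts because $2\mu>n$, and this gives
\begin{align*}
0=\int\langle L_0h,h\rangle&=\int v^2|\nabla(h/v)|^2-\frac{\Delta v}v|h|^2-2\langle\mathring Rh,h\rangle\\
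&\geq\int v^2|\nabla(h/v)|^2+(n-3)(1-z^n)|h|^2\,.
\end{align*}
Hence $h/v$ is parallel. It tends to zero because $\mu>n-1$, so $h=0$.
\end{proof}

The lattice $\Lambda$ projects along $\theta$ onto a lattice in $\R^{m-2}$. Choose a lattice $\Gamma\subset\R^{m-2}$ that contains this projection with index $N$. Let $G$ be the compact group of isometries of $g_0$ generated by all translations in $\theta$, $\tau$ and $t$, the translations of $x$ by $\Gamma$, and the three involutions
$$
\tau\mapsto-\tau\,,\qquad t\mapsto-t\,,\qquad(\theta,x)\mapsto(-\theta,-x)\,.
$$
The components of a $G$-invariant tensor $u$ depend only on $(r,x)$. In particular, estimates for such tensors on $M_0$ do not depend on $\beta$. For $k$ in the dual lattice $\Gamma^*:=\{k\mid k\cdot\Gamma\subset2\pi\mathbb Z\}$, let $\hat u_k(z)$ be the average of $e^{-ik\cdot x}u$ over $\R^{m-2}/\Gamma$.

\begin{lemma}\label{modes}
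Let $u\in C^2_\mu$ be a $G$-invariant symmetric two-tensor on $\{r\geq2\}$ with $L_0u\in C^0_{\mu+1}$. For each $k\in\Gamma^*$ there is a constant, tangential, trace-free matrix $Y_k(u)$, linear in $u$, such that
\begin{equation}\label{Yk}
\hat u_k=z^nY_k(u)+\cO_2(z^{\mu+1})\,,\qquad |Y_k(u)|\leq C_k\big(\|u\|_{C^2_\mu}+\|L_0u\|_{C^0_{\mu+1}}\big)\,.
\end{equation}
If moreover $E(g_0+u)=0$, and $\DN^{(d)}$ is the Dirichlet-to-Neumann tensor of $g_0+u$, then the $k$th Fourier coefficient of $\DN^{(d)}-\DN_0$ is $n!\,Y_k(u)$.
\end{lemma}

\begin{proof}
Let $D:=z\partial_z$. The indicial operator of $L_0$ is $-D^2+nD+c$, where $c=0$ on tangential trace-free components, $c=n+1$ on mixed components, and $c=2n$ on the remaining two components~\cite[Section 2]{GL}. We have $g_0-g_{\rm hyp}=\cO_\infty(z^n)$, and on the $k$th mode each $e_i$ acts as multiplication by $\cO(z)$. Therefore
$$
(-D^2+nD+c)\,\hat u_k=\cO(z^{\mu+1})\,,
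$$
with a constant controlled by the norms in~\eqref{Yk}. The characteristic roots are $\{0,n\}$ for $c=0$ and $\{-1,n+1\}$ for $c=n+1$. For $c=2n$ they lie outside $[-1,n+1]$. The only root in $[\mu,\mu+1]$ is $n$, so variation of parameters gives~\eqref{Yk}.

Now let $g_0+u$ be Einstein. Since $\mu>2$, the metric $z^2(g_0+u)$ is $C^2$ up to $\Sigma$ and Lemma~\ref{weyl} applies. In frame components
$$
W^{g_0+u}-W^{g_0}=W'_{g_{\rm hyp}}u+\cO(z^{2\mu})\,.
$$
By conformal invariance, $W'_{g_{\rm hyp}}$ is $z^2$ times the linearized Weyl operator of $dz^2+\bar g$, applied to the frame components of $u$. By~\eqref{Yk} and the computation giving~\eqref{Wlin}, the $k$th mode of $(W'_{g_{\rm hyp}}u)(e_0,e_i,e_0,e_j)$ is
$$
-\tfrac12n(n-2)z^nY_k(u)_{ij}+\cO(z^{\mu+1})\,.
$$
Now take Fourier coefficients in~\eqref{DNW}.
\end{proof}

\section{Inhomogeneous Fillings}\label{fillings}

We shall modify $M_0$ along
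$$
Z:=\{r=1,\ x\in\Gamma\}\,.
$$
This set consists of $N$ copies of $S^1_\beta\times T^{n-m}$, each of codimension $m$, which $G$ permutes transitively. Near the component through $x=0$ we use the transverse coordinate
$$
y:=\big(s\cos\tfrac{n\theta}2,\ s\sin\tfrac{n\theta}2,\ x\big)\in\R^m\,,
$$
and we transport it to the other components by $G$. Then
$$
g_0=\gE+a\,,\qquad \gE:=|dy|^2+d\tau^2+|dt|^2\,,
$$
where $a$ is smooth, depends only on $y$, and is $\cO_\infty(|y|^2)$. The stabilizer of a component acts on $y$ through a compact group $G_0\subset O(m)$. This group rotates the first two coordinates, and it has an element acting as $-1$ on the others. So $G_0$ {\it fixes no non-zero vector}. Fix a small $\rho_0>0$ such that the $N$ tubes $\{|y|<3\rho_0\}$ are embedded, disjoint, and contained in $\{r<3/2\}$.

\subsection{Point sources}
The Riemannian Schwarzschild metric with horizon radius $\ve$, multiplied by a flat factor, is
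\begin{equation}\label{Schw}
S_\ve:=\Big(\frac{4-\vartheta}{4+\vartheta}\Big)^2d\tau^2+\Big(1+\frac\vartheta4\Big)^{\frac4{m-2}}|dy|^2+|dt|^2\,,\qquad\vartheta:=\Big(\frac\ve{|y|}\Big)^{m-2}\leq4\,.
\end{equation}
It is Ricci-flat. It closes up smoothly at $\vartheta=4$, to a metric on $\R^2\times S^{m-1}\times T^{n-m}$, provided that
$$
\beta=\frac{4\pi\ve}{m-2}\,.
$$
We define $\ve$ by this relation. For $|y|\geq\ve$,
\begin{equation}\label{Sexp}
S_\ve=\gE+\ve^{m-2}\,\Theta_0+w\,,\qquad w=\cO_\infty(\vartheta^2)\,,
\end{equation}
where
$$
\Theta_0:=|y|^{2-m}A\,,\qquad A:=\frac{|dy|^2}{m-2}-d\tau^2\,.
$$
Our first task is to continue $\Theta_0$ to all of $M_0\setminus Z$.

\begin{proposition}\label{green}
There is a smooth $G$-invariant tensor $\Theta$ on $M_0\setminus Z$, independent of $\beta$, with $L_0\Theta=0$ and $E'_{g_0}\Theta=0$, such that $\Theta=\cO_\infty(z^\mu)$ near $\Sigma$ and
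$$
b:=\Theta-\Theta_0=\cO_\infty\big(|y|^{\frac52-m}\big)\quad\text{near }Z\,.
$$
\end{proposition}

\begin{proof}
On tensors whose components depend only on $y$ we have $L_0=-\Delta_y+P$, where
$$
P=\cO_\infty(|y|^2)\,\partial_y^2+\cO_\infty(|y|)\,\partial_y+\cO_\infty(1)\,.
$$
Let $\nu:=m-\frac52$, so that $0<\nu<m-2$. On a punctured ball, the Newtonian potential gives a right inverse for $\Delta_y$ from the scale-invariant H\"older space with weight $|y|^{-\nu-2}$ to the one with weight $|y|^{-\nu}$. Its norm is independent of the radius, while the norm of $P$ in the opposite direction tends to zero with the radius. Also $P\Theta_0=\cO_\infty(|y|^{2-m})$ lies in the first of these spaces. A Neumann series now gives $\Theta_1=\cO_2(|y|^{-\nu})$ with $L_0(\Theta_0+\Theta_1)=0$ on a small punctured ball. Interior estimates bound its higher derivatives.

Since $\nu<m-2$, as distributions $L_0(\Theta_0+\Theta_1)=cA\,\delta_Z$ with $c=(m-2)|S^{m-1}|$. Cut off this local solution near each component of $Z$, remove the resulting smooth compactly supported error by Lemma~\ref{nondeg}, and average over $G$. This gives $\Theta$ with the stated asymptotics and $L_0\Theta=cA\,\delta_Z$.

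By~\eqref{ids} it remains to prove that $\cB\Theta=0$. Pairing $\cB(A\delta_Z)$ with a test one-form $\omega$ gives the integral over $Z$ of $\langle A-\frac12(\tr A)\gE,\nabla\omega\rangle$. Here
$$
A-\tfrac12(\tr A)\gE=-\frac{(m-1)\,d\tau^2+|dt|^2}{m-2}
$$
is constant and tangent to $Z$, and the Christoffel symbols of $g_0$ vanish on $Z$. So the integral is zero. Therefore $(\nabla^*\nabla+n)\cB\Theta=\cB L_0\Theta=0$ on all of $M_0$. The one-form $\cB\Theta$ is then smooth and decaying, and it vanishes by the maximum principle.
\end{proof}

Next we show that the source affects every Fourier mode at infinity.

\begin{proposition}\label{nonzero}
For every $k\in\Gamma^*$ one has $Y_k(\Theta)\neq0$.
\end{proposition}

\begin{proof}
Suppose that $Y_k(\Theta)=0$. Then $u:=e^{ik\cdot x}\hat\Theta_k$ solves $E'_{g_0}u=0$ on $\{s>0\}$, and $u=\cO_2(z^{\mu+1})$. We show that $u$ is pure gauge, and then that this contradicts its behavior at $s=0$.

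Write $g_0=ds^2+\gamma_s$, and note that $z$ is comparable to $e^{-s}$. Define $X=\xi\partial_s+X^i\partial_i$ by integrating
$$
2\partial_s\xi=u(\partial_s,\partial_s)\,,\qquad(\gamma_s)_{ij}\,\partial_sX^j=u(\partial_s,\partial_i)-\partial_i\xi
$$
from $s=\infty$. Then $\xi=\cO_2(z^{\mu+1})$ and $X^i=\cO_2(z^{\mu+2})$. So $u-\cL_Xg_0=\gamma_s(q\,\cdot,\cdot)$ for a tangential endomorphism $q=\cO_1(z^{\mu+1})$.

For any metric $ds^2+\gamma_s$ with shape operator $K:=\frac12\gamma_s^{-1}\partial_s\gamma_s$, the Einstein equations include
$$
\partial_sK+(\tr K)K-\gamma_s^{-1}\Ric(\gamma_s)=n\operatorname{Id}\,,\qquad\partial_s\tr K+\tr K^2=n\,.
$$
For $g_0$ the slices are flat and $K=\operatorname{Id}+\cO(z^n)$. The variation of $K$ is $p:=\frac12\partial_sq+[K,q]$, and on the $k$th mode the variation of $\gamma_s^{-1}\Ric(\gamma_s)$ is $\cO(z^2|q|)$. Linearize the trace-free part of the first equation, and the second equation. With $p^\circ$ the trace-free part of $p$, we obtain
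$$
\partial_sq\equiv2p\,,\qquad\partial_sp^\circ\equiv-np^\circ\,,\qquad\partial_s\tr p\equiv-2\tr p\,,
$$
modulo terms that are linear in $(q,p)$, with coefficients smooth for $s>0$ and $\cO(e^{-2s})$ at infinity.

The displayed constant coefficient system is diagonalizable, with eigenvalues $0$, $-2$ and $-n$. Use a norm for which an eigenbasis is orthonormal. A non-zero solution $v=(q,p)$ of the full system then obeys $\partial_s\log|v|\geq-n-Ce^{-2s}$ for $s\geq1$, and so $|v|\geq ce^{-ns}$ with $c>0$. Our solution is $\cO(e^{-(n+\frac12)s})$. Hence it vanishes, and $u=\cL_Xg_0$ for all $s>0$. In particular
\begin{equation}\label{gauge}
u(\partial_s,\partial_s)=2\partial_s\xi\,,\qquad u(\partial_\tau,\partial_\tau)=\xi\,\partial_s(r^2)\,.
\end{equation}

Now let $s\to0$. Near $Z$ we have $e^{-ik\cdot x}\Theta=\Theta_0+\cO(|y|^{5/2-m})$, and the integral of this error over $x\in\R^{m-2}$, $|x|<\rho_0$, stays bounded. The integral of $|y|^{2-m}=(s^2+|x|^2)^{(2-m)/2}$ is a positive multiple of $|\log s|$, up to a bounded term. So $u(\partial_s,\partial_s)=\cO(|\log s|)$, while $u(\partial_\tau,\partial_\tau)$ is unbounded. By the first equation in~\eqref{gauge}, $\xi$ is bounded. By the second, $u(\partial_\tau,\partial_\tau)$ is then bounded too, which is a contradiction.
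\end{proof}

\subsection{Gluing}
Let $M_\ve$ be obtained from $M_0$ by deleting the tubes $\{\vartheta>4\}$ and collapsing the $\tau$-circles on their boundaries, as in~\eqref{Schw}. The group $G$ acts on $M_\ve$. Let $\eta$ be a smooth function equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Define
$$
g_\ve:=\begin{cases}
S_\ve+\eta(|y|/\ve)\,(a+\ve^{m-2}b)&\text{on }\{|y|\leq\rho_0\}\,,\\[1mm]
g_0+\ve^{m-2}\Theta+\big(1-\eta(|y|/\rho_0)\big)\,w&\text{outside }\{|y|<2\ve\}\,.
\end{cases}
$$
The two expressions agree on the overlap by~\eqref{Sexp}. On $\{|y|\leq\rho_0\}$ we have
\begin{equation}\label{close}
g_\ve-S_\ve=\cO_\infty(|y|^2+\ve^{1/2})\,.
\end{equation}
So, for small $\rho_0$ and $\ve$, the tensor $g_\ve$ is a smooth $G$-invariant metric. Let $\rho:=\min(|y|,\rho_0)$ on the tubes, and $\rho:=\rho_0$ elsewhere. Below, all constants are independent of $\ve$.

The metrics $\rho(p)^{-2}g_\ve$ have uniformly bounded curvature, with all derivatives, on a ball of small fixed radius about $p$. Let $B_p$ be this ball, lifted to $T_pM_\ve$ by the exponential map and equipped with the rescaled metric. Put
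$$
\lambda:=m-\tfrac94\in(0,m-2)\,,\qquad\varpi:=(\ve/\rho)^\lambda z^\mu\,.
$$
Let $\cX$ and $\cY$ be the spaces of $G$-invariant symmetric two-tensors with norms
\begin{align*}
\|h\|_\cX&:=\sup_p\,\varpi(p)^{-1}\|\rho(p)^{-2}h\|_{C^{2,\alpha}(B_p)}\,,\\
\|f\|_\cY&:=\sup_p\,\varpi(p)^{-1}\|f\|_{C^{0,\alpha}(B_p)}\,.
\end{align*}
Thus $|h|_{g_\ve}\leq\varpi\|h\|_\cX$ and $|f|_{g_\ve}\leq\rho^{-2}\varpi\|f\|_\cY$. For fixed $\ve$, these spaces are the $G$-invariant parts of $C^{2,\alpha}_\mu$ and $C^{0,\alpha}_\mu$.

\begin{lemma}\label{error}
One has $\|E(g_\ve)\|_\cY\leq C\ve^{1/2}$. Outside $\{|y|<\rho_0\}$, moreover, $E(g_\ve)=\cO_\infty(\ve^{2m-4}z^{2\mu})$.
\end{lemma}

\begin{proof}
The second statement holds because $E(g_0)=0=E'_{g_0}\Theta$, and the term involving $w$ is compactly supported and $\cO_\infty(\ve^{2m-4})$ there. This region contributes at most $C\ve^{2m-4-\lambda}=C\ve^{m-7/4}$ to the norm. By~\eqref{close}, the region $\{|y|\leq2\ve\}$ contributes at most $C\ve^{1/2}$.

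In between, consider an annulus on which $|y|$ is comparable to a constant $\rho$, and rescale it to unit size. The operator $E$ becomes $E_\rho(g):=\Ric(g)+n\rho^2g$. Let $Q_{\rho,g}(u):=E_\rho(g+u)-E_\rho(g)-E'_{\rho,g}u$, and put $u:=S_\ve-\gE$. Then
$$
g_\ve-g_0=u+\ve^{m-2}b=\ve^{m-2}\Theta+w\,.
$$
Now $\Theta$ solves the linearized equation at $g_0$. Since $S_\ve$ is Ricci-flat for every $\ve$, the tensor $\Theta_0$ solves the linearized Ricci-flat equation at $\gE$. Hence
$$
E_\rho(g_\ve)=E'_{\rho,g_0}w+Q_{\rho,g_0}(u+\ve^{m-2}b)\,,\qquad 0=E'_{0,\gE}w+Q_{0,\gE}(u)\,.
$$
With all derivatives, we have $u=\cO(\vartheta)$, $w=\cO(\vartheta^2)$, $\ve^{m-2}b=\cO(\vartheta\rho^{1/2})$ and $g_0-\gE=\cO(\rho^2)$. Subtracting the two equations gives $E_\rho(g_\ve)=\cO_\infty(\vartheta^2\rho^{1/2})$. The contribution to the norm is at most $C\rho^{1/2}(\ve/\rho)^{m-7/4}\leq C\ve^{1/2}$.
\end{proof}

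To invert $L_{g_\ve}$ we need the infinitesimal rigidity of the Schwarzschild metric among static metrics. Results of this type are known from mode analysis~\cite{Ko}. Appendix~\ref{app} proves the precise version used here.

\begin{lemma}\label{rigid}
Let $S$ be the metric~\eqref{Schw} on $\R^2\times S^{m-1}$, with $\ve=1$ and without the flat factor. Let $G_0\subset O(m)$ be a compact group that fixes no non-zero vector. If $h$ is a smooth $O(2)\times G_0$-invariant symmetric two-tensor with $\Delta_Lh=0$ and $h=\cO(|y|^{-\lambda})$ for some $\lambda>0$, then $h=0$.
\end{lemma}

\begin{proposition}\label{inverse}
For small $\ve$ the operator $L_{g_\ve}:\cX\to\cY$ is invertible, and its inverse is bounded independently of $\ve$.
\end{proposition}

\begin{proof}
We first prove that $\|h\|_\cX\leq C\|L_{g_\ve}h\|_\cY$. Schauder estimates on the balls $B_p$ give
$$
\|h\|_\cX\leq C\big(\|L_{g_\ve}h\|_\cY+\sup\varpi^{-1}|h|\big)\,.
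$$
So if the estimate fails, there are $\ve_i\to0$, tensors $h_i$ and points $p_i$ such that
$$
\|h_i\|_\cX\leq C\,,\qquad\|L_{g_{\ve_i}}h_i\|_\cY\to0\,,\qquad|h_i|(p_i)=\varpi(p_i)\,.
$$
We pass to subsequences freely.

The tensors $\tilde h_i:=\ve_i^{-\lambda}h_i$ are independent of $\tau$, so we may regard them on one fixed copy of $M_0\setminus Z$. They converge there in $C^2_{\rm loc}$ to a solution of $L_0\tilde h=0$ with $\tilde h=\cO_2(\rho^{-\lambda}z^\mu)$. Because $\lambda<m-2$, the equation holds across $Z$ in the sense of distributions. So $\tilde h$ is smooth, and it vanishes by Lemma~\ref{nondeg}. Next let $\zeta$ be a cutoff supported in $\{r\geq3/2\}$ and equal to $1$ on $\{r\geq2\}$. On its support $g_\ve-g_0=\cO_\infty(\ve^{m-2})$, so $L_0(\zeta\tilde h_i)\to0$ in $C^{0,\alpha}_\mu$. By Lemma~\ref{nondeg} again, $\zeta\tilde h_i\to0$ in $C^{2,\alpha}_\mu$. Thus $\varpi^{-1}|h_i|\to0$ uniformly on $\{\rho\geq c\}$ for every $c>0$, and so $\rho_i:=\rho(p_i)\to0$.

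Suppose that $\rho_i/\ve_i\to\infty$. Rescale lengths by $\rho_i^{-1}$ and divide $h_i$ by $\varpi(p_i)$. The limit is a non-zero tensor whose components are harmonic functions on $\R^m\setminus\{0\}$, bounded by $C|y|^{-\lambda}$. This is impossible for $0<\lambda<m-2$.

Otherwise $\rho_i/\ve_i$ is bounded, and we rescale lengths by $\ve_i^{-1}$. By~\eqref{close}, the limit is a non-zero solution of $\Delta_Lh=0$ for the metric $S+|dt|^2$, with $h=\cO(|y|^{-\lambda})$. It is independent of $t$, and invariant under $t\mapsto-t$ and under $O(2)\times G_0$. So it has no mixed components. Its components along the flat factor are decaying harmonic functions for $S$, and therefore vanish. The remaining part vanishes by Lemma~\ref{rigid}. This contradiction proves the estimate.

For surjectivity, fix $\ve$, and modify $g_\ve$ by cutting off $\Theta$ near $\Sigma$. The resulting metrics $g'$ are $G$-invariant and smoothly conformally compact. As the cutoff recedes, $L_{g'}\to L_{g_\ve}$ in operator norm. So eventually $L_{g'}$ obeys the estimate with constant $2C$, and it is invertible by the Fredholm alternative. A Neumann series then inverts $L_{g_\ve}$.
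\end{proof}

\begin{proposition}\label{exist}
For small $\ve$ there is a smooth $h\in\cX$ with $\|h\|_\cX\leq C\ve^{1/2}$ such that $g^o:=g_\ve+h$ is a filling of $(\Sigma,[\bar g])$.
\end{proposition}

\begin{proof}
By~\eqref{ids}, the gauged equation
\begin{equation}\label{gauged}
E(g_\ve+h)+\delta^*_{g_\ve+h}\cB_{g_\ve}h=0
\end{equation}
has the form $E(g_\ve)+\frac12L_{g_\ve}h+Q(h)=0$, where $Q$ vanishes to second order. The weight $\varpi$ is uniformly bounded, so on a small fixed ball in $\cX$,
$$
\|Q(h)-Q(h')\|_\cY\leq C\big(\|h\|_\cX+\|h'\|_\cX\big)\|h-h'\|_\cX\,.
$$
Lemma~\ref{error}, Proposition~\ref{inverse} and the contraction principle give a solution with $\|h\|_\cX\leq C\ve^{1/2}$. It is smooth by elliptic regularity.

Let $\omega:=\cB_{g_\ve}h$, and apply $\cB_{g^o}$ to~\eqref{gauged}. By~\eqref{ids} we get $(\nabla^*\nabla-\Ric)\omega=0$ for the metric $g^o$. Here $-\Ric=ng^o+\delta^*\omega$ and $|\delta^*\omega|\leq C\ve^{1/2}\rho^{-2}$. Since $\omega=\cO_1(z^\mu)$ we may integrate by parts, and so
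\begin{equation}\label{omega}
\int|\nabla\omega|^2+n|\omega|^2\leq C\ve^{1/2}\int\rho^{-2}|\omega|^2\,.
\end{equation}
The area radius $R:=|y|(1+\vartheta/4)^{2/(m-2)}$ is comparable to $|y|$. With respect to $S_\ve$ it obeys $\Delta\log R=(m-2)R^{-2}$ and $|\nabla\log R|\leq R^{-1}$. One integration by parts gives the Hardy inequality
$$
\int R^{-2}f^2\leq\frac4{(m-2)^2}\int|\nabla f|^2
$$
for compactly supported $f$. On $\{|y|\leq\rho_0\}$ the metrics $g^o$ and $S_\ve$ are uniformly equivalent. Taking $f$ to be $|\omega|$ times a fixed cutoff, we find that $\int\rho^{-2}|\omega|^2\leq C\int|\nabla\omega|^2+|\omega|^2$. For small $\ve$, this and~\eqref{omega} force $\omega=0$. Hence $E(g^o)=0$.

Finally, $g^o-g_0\in C^{2,\alpha}_\mu$ near $\Sigma$ and $\mu>2$. So $z^2g^o$ is $C^2$ up to $\Sigma$ and induces $\bar g$ there. By the regularity theorem recalled in Section~\ref{flat}, $g^o$ is smoothly conformally compact.
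\end{proof}

\subsection{Dirichlet-to-Neumann tensors}
The weight $\lambda$ was chosen so that, near $\Sigma$, the correction $h$ is smaller than the point source term. We can therefore read off the Neumann data of $g^o$.

\begin{proposition}\label{expansion}
Let $\DN^{(d)}$ be the Dirichlet-to-Neumann tensor of $g^o$, and fix $k\in\Gamma^*$. As $\ve\to0$, the $k$th Fourier coefficient of $\DN^{(d)}-\DN_0$ equals
$$
n!\,\ve^{m-2}\,Y_k(\Theta)+\cO\big(\ve^{m-\frac74}\big)\,.
$$
In particular it is non-zero for small $\ve$.
\end{proposition}

\begin{proof}
On $\{r\geq2\}$ we have $g^o=g_0+\ve^{m-2}\Theta+h$, where
$$
\|h\|_{C^{2,\alpha}_\mu}\leq C\ve^{\frac12+\lambda}=C\ve^{m-\frac74}\,.
$$
By~\eqref{gauged} and Lemma~\ref{error}, in this region
$$
L_0h=(L_0-L_{g_\ve})h-2E(g_\ve)-2Q(h)=\cO(\ve^{2m-4}z^{2\mu})\,.
$$
Since $2\mu\geq\mu+1$ and $2m-4\geq m-\frac74$, the estimate in~\eqref{Yk} gives $Y_k(h)=\cO(\ve^{m-7/4})$. The formula follows from the last part of Lemma~\ref{modes}. Its leading term is non-zero by Proposition~\ref{nonzero}.
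\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Take $M_+=M_\ve$ with the metric $g^o$ of Proposition~\ref{exist}. The map $\pi_1(\Sigma)\to\pi_1(M_0)$ is onto, and deleting tubes of codimension $m\geq3$ does not change the fundamental group. Each piece that is glued in is a copy of $D^2\times S^{m-1}\times T^{n-m}$, whose fundamental group is generated by that of its boundary. By van Kampen's theorem $\pi_1(\Sigma)\to\pi_1(M)$ is onto. As $\Sigma$ is connected, $\pi_1(M,\Sigma)=0$.

The metric $g^o$ is $G$-invariant. The subgroup $O(2)\subset G$ acts in the standard way on the discs $D^2$ and has no fixed points outside the glued pieces. This proves (i).

The tensor $\DN^{(d)}$ is $G$-invariant, so it is a $\Gamma$-periodic function of $x$ alone. Pick a basis $k_1,\ldots,k_{m-2}$ of $\Gamma^*$. By Proposition~\ref{expansion}, for small $\ve$ the corresponding Fourier coefficients of $\DN^{(d)}$ are all non-zero. A translation with $x$-component $x_0$ multiplies them by $e^{ik_j\cdot x_0}$. If it preserves $\DN^{(d)}$, then $x_0\in\Gamma$. In that case it belongs to $G$ and so extends. Conversely, a translation that extends preserves $\DN^{(d)}$ by Lemma~\ref{weyl}. The translations with $x_0\in\Gamma$ form a subgroup of codimension $m-2$ with $N$ components. This proves (ii).
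\end{proof}

\begin{proof}[Proof of Theorem~\ref{four}]
Apply Theorem~\ref{main} with $m=n=3$. The manifold $M$ is obtained from $D^2\times T^2$ by replacing $N$ copies of $S^1\times D^3$ with $D^2\times S^2$, so $\chi(M)=2N$. The Killing fields that extend are the combinations of $\partial_\theta$ and $\partial_\tau$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{static}]
For (a), take $m=n$. By $O(2)$-invariance, $g^o=V^2d\tau^2+\gamma$ with $V$ and $\gamma$ independent of $\tau$. Then $-V^2d\tau^2+\gamma$, with $\tau\in\R$, solves the Lorentzian Einstein equations. The zero set of $V$ consists of $N$ spheres, and smoothness of $g^o$ gives $|dV|=2\pi/\beta$ on each of them. The mass is a positive multiple of
$$
-\int_{T^{d-2}}\DN^{(d)}(\partial_\tau,\partial_\tau)\,.
$$
By~\eqref{DN0} and Proposition~\ref{expansion} with $k=0$, the mean of the integrand tends to $(n-1)!$. So the mass is negative for small $\beta$.

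For (b), take $m=n-1$, so that $t$ is a single circle coordinate. The metric $g^o$ is invariant under translation and reflection of $t$, and $\partial_t$ has no zeros. Hence $g^o=V^2dt^2+\gamma$ with $V>0$ and $\gamma$ complete. The spacetime $-V^2dt^2+\gamma$ has negative mass for the same reason as before. By~\eqref{close} and Proposition~\ref{exist}, near the glued pieces $\ve^{-2}g^o$ converges in $C^2$ to $S+dt^2$. So the supremum of the scalar $R_{abcd}R^{abcd}$, which is the same in both signatures, tends to infinity as $\beta\to0$. For the soliton, this scalar is bounded in terms of $n$ by~\eqref{sec}.
\end{proof}

\begin{remark}
The construction needs a short circle in the boundary, and a positive-dimensional set in the core along which to place the black holes. It does not decide isometry extension for fillings of the ball, or for $S^1\times S^2$ with a product metric. It also gives no horizon-free example in spacetime dimension four.
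\end{remark}

\appendix

\section{Proof of Lemma~\ref{rigid}}\label{app}

The first part of the proof is a linear version of the level set method of Israel~\cite{Is}. In this appendix $s$ is the distance from the horizon, a dot denotes $\partial_s$, and $\sigma$ is the unit round metric on $S^{m-1}$. Then
$$
S=V^2d\tau^2+ds^2+R^2\sigma\,,\qquad V^2=1-R^{2-m}\,,\qquad\dot R=V\,,\qquad\dot V=\tfrac{m-2}2R^{1-m}\,.
$$
We may assume that $\lambda<1$. Interior estimates give $\nabla^jh=\cO(R^{-\lambda-j})$. The one-form $\cB h$ decays and solves $\nabla^*\nabla\cB h=0$, so it vanishes. Hence $\Ric'_Sh=0$.

\smallskip

{\it Step 1: choice of gauge.} By $O(2)$-invariance,
$$
h=2uV^2d\tau^2+h_{ss}\,ds^2+ds\otimes\psi+\psi\otimes ds+h^\top\,,
$$
where $\psi$ and $h^\top$ are tangent to the spheres. Smoothness at the horizon implies that $u$, $h_{ss}$ and $h^\top$ are even in $s$, that $\psi$ is odd, and that $h_{ss}=2u$ at $s=0$. Put $\xi:=uV/\dot V$. Define a vector field $U$ tangent to the spheres by
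$$
R^2\sigma(\dot U,\cdot)=\psi-d_\sigma\xi\,,\qquad U|_{s=0}=0\,.
$$
Since $\xi$ is odd and $U$ is even, $X_1:=\xi\partial_s+U$ is smooth on $\R^2\times S^{m-1}$. By construction
$$
h-\cL_{X_1}S=2\phi\,ds^2+R^2q\,,\qquad\phi=\tfrac12h_{ss}-\dot\xi\,,
$$
where $q(s)$ is a symmetric two-tensor on the sphere. Moreover
\begin{equation}\label{phibc}
\phi|_{s=0}=0\,,\qquad\phi=\cO(R^{m-2-\lambda})\,.
\end{equation}

\smallskip

{\it Step 2: $\phi=0$.} Consider a metric $V(s)^2d\tau^2+\ell^2ds^2+\sigma_s$, and set $K:=\frac12\sigma_s^{-1}\dot\sigma_s$ and $H:=\dot V/V+\tr K$. The $\tau\tau$ and $ss$ components of $\Ric=0$ read
$$
\partial_s\big(\ell^{-1}\dot V\sqrt{\det\sigma_s}\,\big)=0\,,\qquad
\dot H-H\,\frac{\dot\ell}\ell+\frac{\dot V^2}{V^2}+\tr K^2+\ell\,\Delta_{\sigma_s}\ell=0\,.
$$
For $S$ we have $\ell=1$, $K=(V/R)\operatorname{Id}$ and $H=\dot V/V+(m-1)V/R$. The variations of $\ell$ and $K$ are $\phi$ and $\frac12\dot q$. The first equation linearizes to $\tr_\sigma\dot q=2\dot\phi$. Using this, the second linearizes to
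$$
\ddot\phi-\Big(\frac{\dot V}V+(m-3)\frac VR\Big)\dot\phi+R^{-2}\Delta_\sigma\phi=0\,.
$$
This equation is elliptic for $s>0$ and has no zeroth order term. The function $R^{m-2}-1$ also solves it. By~\eqref{phibc} and the maximum principle, $|\phi|\leq c\,(R^{m-2}-1)$ for every $c>0$. So $\phi=0$, and $\tr_\sigma\dot q=0$.

\smallskip

{\it Step 3: $h$ is pure gauge.} The linearized Codazzi equation now says that $\dot q$ is divergence-free. So $\dot q$ is transverse-traceless. By the York decomposition on the sphere,
$$
q=q^{\rm TT}(s)+\cL_{U_0}\sigma+f\sigma\,,
$$
with $U_0$ and $f$ independent of $s$. The tangential equation $\dot K+HK=\sigma_s^{-1}\Ric(\sigma_s)$ linearizes to
\begin{equation}\label{tang}
\ddot q+H\dot q=2R^{-2}\mathcal Eq\,,\qquad\mathcal E:=\Ric'_\sigma-(m-2)\,.
\end{equation}
The operator $\mathcal E$ annihilates $\cL_{U_0}\sigma$, and it acts as $\frac12(\nabla^*\nabla+2)$ on transverse-traceless tensors. Also
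$$
\mathcal E(f\sigma)=-\tfrac12\big((m-3)\nabla^2f+(\Delta_\sigma f)\sigma\big)-(m-2)f\sigma\,,
$$
which is orthogonal to the transverse-traceless tensors. So~\eqref{tang} splits into two parts.

One part is $\mathcal E(f\sigma)=0$, whose trace gives $\Delta_\sigma f=-(m-1)f$. Thus $f$ is a first spherical harmonic, and $f\sigma=-\nabla^2f$ is a Lie derivative of $\sigma$.

The other part shows that $F:=\|q^{\rm TT}\|^2_{L^2(\sigma)}$ obeys $\partial_s(VR^{m-1}\dot F)\geq0$. Since $V=0$ at $s=0$, the function $F$ is non-decreasing. But $q^{\rm TT}$ is also the transverse-traceless part of $R^{-2}h^\top$, so $F\to0$ at infinity. Hence $q^{\rm TT}=0$.

We conclude that $h=\cL_XS$ for a smooth vector field $X$. After averaging, $X$ is invariant under $O(2)\times G_0$. Since $\cB h=0$, the last identity in~\eqref{ids} gives $\nabla^*\nabla X=0$.

\smallskip

{\it Step 4: $h=0$.} Differentiating $h=\cL_XS$ and permuting indices expresses $\nabla^2X$ in terms of $\nabla h$ and the curvature applied to $X$. So
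$$
|\nabla^2X|\leq CR^{-m}|X|+CR^{-1-\lambda}\,.
$$
Because $m\geq3$, Gronwall's inequality along radial geodesics shows that $\nabla X$ is bounded. Hence $X=\cO(R)$ and $\nabla^2X=\cO(R^{-1-\lambda})$.

In the coordinates of~\eqref{Schw}, invariance under $O(2)$ gives $X=X^i(y)\partial_{y^i}$, and then $\partial^2X^i=\cO(|y|^{-1-\lambda})$. So $\partial X=\Omega+\cO(|y|^{-\lambda})$ for a constant matrix $\Omega$. This matrix commutes with $G_0$, and it is skew because $h\to0$. Subtracting the invariant Killing field $\Omega y$ from $X$, we may assume that $X=\cO_2(|y|^{1-\lambda})$.

The equation $\nabla^*\nabla X=0$ now gives $\Delta_yX^i=\cO(|y|^{-2-\lambda})$. Cut off $X^i$ to a function on $\R^m$. Since $0<\lambda<1\leq m-2$, the Newtonian potential of its Laplacian is $\cO(|y|^{-\lambda})$. The difference is an entire harmonic function of sublinear growth, and so is constant. Thus $X$ tends to a constant vector. This vector is fixed by $G_0$, so it is zero. Finally $|X|^2$ is subharmonic and tends to zero, so $X=0$ and $h=0$.\hfill$\square$

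\end{document}
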